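\documentclass[12pt,reqno]{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\VC}{{\rm VC}}

\begin{document}
\title{Dimension, noise and the optimal\\ $K$-convexity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pisier's $K$-convexity theorem says that the Rademacher projection of a
Banach space is bounded unless the space contains almost isometric copies
of $\ell_1^k$ for all $k$. We find the optimal quantitative form of this
theorem. If the projection has norm $K$, then the space contains a
$(1+\e)$-copy of $\ell_1^k$ with $k \ge c(\e) K^2$. The bounds on $k$
available before were powers of $\log K$. Thus the Rademacher projection is
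controlled by the square root of a Vapnik-Chervonenkis dimension. Among the
consequences are the sharp dependence of $K$ on the type and infratype
constants, and a short elementary proof of Pisier's theorem itself.
\end{abstract}

\section{Introduction}

Let $X$ be a Banach space, and let $f$ be a function from the discrete cube
$\Omega_n = \{-1,1\}^n$ to $X$. Expand it in the Walsh system,
$f(\eta) = \sum_S \hat f(S) \eta^S$, where $\eta^S = \prod_{j \in S} \eta_j$.
The {\em Rademacher projection} $R$ keeps the terms with $|S| = 1$. We
denote its norm on $L_2(\Omega_n; X)$ by $K_n(X)$, and call
$K(X) = \sup_n K_n(X)$ the {\em $K$-convexity constant} of $X$. This
constant controls the duality between type and cotype, the product of the
mean widths of a convex body and its polar, and the norms of projections
onto Euclidean subspaces (see \cite{MS}, \cite{Pi89}). In 1982, G.~Pisier
\cite{Pi82} proved that $K(X)$ is finite unless, for all $k$ and $\e > 0$,
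the space contains a {\em $(1+\e)$-copy of $\ell_1^k$}. By this we mean
vectors $x_1, \ldots, x_k$ in the unit ball such that
$$
\Big\| \sum_{i=1}^k a_i x_i \Big\| \ge \frac{1}{1+\e} \sum_{i=1}^k |a_i|
\qquad \text{for all real } (a_i).
$$

When a quantity can be large only in the presence of $\ell_1^k$, one wants
to know how large $k$ has to be. For Rademacher averages this is the subject
of Elton's Theorem \cite{E}. After the work of A.~Pajor \cite{Pa} and
M.~Talagrand \cite{T92}, its optimal form was found by S.~Mendelson and
R.~Vershynin \cite{MV02} (see also \cite{MV03}, \cite{RV}): if
$x_1, \ldots, x_n$ lie in the unit ball and
$\E \|\sum \eta_i x_i\| \ge \delta n$, then $c \delta^2 n$ of these vectors
satisfy a lower $\ell_1$-estimate with constant $c\delta$.

For the Rademacher projection much less has been known. Sharp estimates
exist in special situations. For example, $K(X)$ is at most a multiple of
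the type $2$ constant. It is also at most $C \log (2d)$, where $d$ is the
distance from $X$ to a Hilbert space (see \cite{Pi89}), and J.~Bourgain
\cite{Bo} showed that this logarithm is needed. In general, however, the
bounds extracted from Pisier's proof are exponential. The best one we know
of has the form
\begin{equation} \label{old}
K(X) \le \exp \big( (C\, T_p(X))^{p'} \big), \qquad p' = p/(p-1),
\end{equation}
where $T_p(X)$ is the type $p$ constant (see \cite{Pi82}, \cite{Ma},
\cite{Na}). It produces copies of $\ell_1^k$ whose dimension is a power of
$\log K(X)$. On the other hand, $X = \ell_\infty^n$ shows that one cannot
expect more than $k \le C K(X)^2$. Our main result closes this gap.

\begin{theorem} \label{main}
There are absolute constants $C, c > 0$ such that the following holds for
all $k \ge 2$ and $0 < \e \le 1/3$. If a Banach space $X$ contains no
$(1+\e)$-copy of $\ell_1^k$, then
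\begin{equation} \label{main upper}
K(X) \le C \, \frac{\sqrt{k}}{\e} \, \log (2/\e).
\end{equation}
Moreover, there is a finite dimensional space $X$ that contains no such
copy and satisfies
\begin{equation} \label{main lower}
K(X) \ge c \, \frac{\sqrt{k}}{\e}.
\end{equation}
\end{theorem}

So every Banach space contains almost isometric copies of $\ell_1^k$ for
all $k \le c(\e) K(X)^2$, and the exponent $2$ is the best possible. The
exponent does not depend on $\e$. This would not follow from an isomorphic
statement by James' blocking argument, which replaces $k$ by $k^{c\e}$. The
dependence on $\e$ is determined up to the factor $\log(2/\e)$, and we do
not know whether this factor can be removed. The case $k = 2$ gives a nearly
sharp bound on the $K$-convexity constant of a uniformly non-square space.

Theorem \ref{main} can be read as a statement about the Vapnik-Chervonenkis
dimension. Regard the dual ball $B_{X^*}$ as a class of functions on $B_X$.
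Following \cite{MV02}, let $\VC(X,t)$ be the supremum of the sizes of the
finite subsets of $B_X$ on which the restriction of this class contains a
coordinate cube of side $t$. By duality, $\VC(X, t) \ge k$ exactly when $X$
contains a $(2/t)$-copy of $\ell_1^k$. Then, for $1 \le t < 2$,
$$
c \sqrt{\log \VC(X,t)} \le K(X) \le C(t) \sqrt{\VC(X,t)}.
$$
The left inequality is classical and is attained by $\ell_1^n$. The right
one is \eqref{main upper} and is attained by $\ell_\infty^n$.

Our first application concerns type and infratype. For $1 < p \le 2$, let
$T_p(X)$ and $I_p(X)$ be the least constants such that, for all finite
sequences $(x_i)$ in $X$ and independent uniform signs $(\eta_i)$,
\begin{align*}
\Big( \E \Big\| \sum \eta_i x_i \Big\|^2 \Big)^{1/2}
  &\le T_p(X) \Big( \sum \|x_i\|^p \Big)^{1/p}, \\
\min_{\eta_i = \pm 1} \Big\| \sum \eta_i x_i \Big\|
  &\le I_p(X) \Big( \sum \|x_i\|^p \Big)^{1/p}.
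\end{align*}
Clearly $I_p(X) \le T_p(X)$. We replace \eqref{old} by
\begin{equation} \label{new}
K(X) \le C p' \log(p') \cdot I_p(X)^{p'/2}.
\end{equation}
For every $p$ the exponent $p'/2$ is optimal, even with $T_p(X)$ in place of
$I_p(X)$. For $p = 2$ we get $K(X) \le C I_2(X)$. This is stronger than the
classical estimate by $T_2(X)$, since infratype $2$ does not imply type $2$
\cite{T04}.

The method also determines the growth of the whole sequence $K_n(X)$. With
absolute constants, for every Banach space and every $n$,
\begin{equation} \label{growth}
K_n(X) \asymp \min \big\{ \sqrt{n}, \, K(X) \big\}.
\end{equation}
Finally, we show that the heat semigroup of the cube is holomorphic on
$L_2(\Omega_n; X)$, uniformly in $n$, in a sector of angle comparable to
$1/K(X)$.

Like Pisier, we study the noise operators $P_\rho$, which multiply
$\eta^S$ by $\rho^{|S|}$. His proof rests on the multiplicative law
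$P_\rho P_{\rho'} = P_{\rho \rho'}$ and on the Beurling-Kato criterion for a
semigroup to be holomorphic \cite{Be}, \cite{Ka}. It gives bounds on
$P_{e^{-z}}$ for $z$ in a sector. The image of a narrow sector under
$e^{-z}$ contains only an exponentially small disc around $0$, and $R$ is
the derivative of $P_\rho$ at $0$. This is the source of the loss in
\eqref{old}. We use an additive law instead: applying different noise levels
to the blocks of a random partition of the coordinates {\em averages} these
levels. It follows that the Taylor series of $P_\rho$ is dominated by its
linear term for as long as $|\rho| \le c/K_n(X)$. Hence a large Rademacher
projection forces the odd part of $P_\rho$ to have norm of constant order at
a very small $\rho$. A majority vote turns this into a large Rademacher
average of $\rho^{-2}$ vectors, to which Elton's argument applies.

Section \ref{s:noise} compares the Rademacher projection with the noise
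operator, and contains the short proof of Pisier's theorem. In Section
\ref{s:isometric} we refine the comparison by finite differences and prove
\eqref{main upper}. The examples for \eqref{main lower} are built in Section
\ref{s:optimal}. Section \ref{s:applications} contains the applications.

All spaces are nonzero and real, unless we say otherwise; a complex space
may always be viewed as a real one. The letters $C$ and $c$ stand for
positive absolute constants, not necessarily the same at each occurrence.

\section{The Rademacher projection and the noise operator} \label{s:noise}

We fix $X$ and write $K_n = K_n(X)$ and $K = K(X)$, allowing $K = \infty$.
The operator norm on $L_2(\Omega_n; X)$ is denoted by $\|\cdot\|_n$. Let
$R_d$ be the projection onto the Walsh terms of degree $d$, so that
$R = R_1$. The noise operator and its odd part are
$$
P_\rho = \sum_{d \ge 0} \rho^d R_d, \qquad
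Q_\rho = \frac{P_\rho - P_{-\rho}}{2} = \sum_{d \text{ odd}} \rho^d R_d .
$$
For $-1 \le \rho \le 1$, the operator $P_\rho$ is the convolution with a
probability measure on $\Omega_n$. So $P_\rho$ and $Q_\rho$ are
contractions. Put
$$
w(s) = \sup_n \|Q_s\|_n, \qquad 0 < s \le 1 .
$$
This function is nondecreasing, because $Q_\rho = P_{\rho/s} Q_s$. The main
result of this section is that a single number, $K$, determines it up to
absolute constants.

\begin{theorem} \label{noise}
For every Banach space and every $0 < s \le 1$,
$$
\min \Big\{ \frac{sK}{2}, \frac{1}{40} \Big\}
\le w(s) \le \min \{ 201 \, sK, \, 1 \}.
$$
\end{theorem}

For an operator $A = \sum_d a_d R_d$ and a set $J \subset \{1, \ldots, n\}$,
let $A^J$ be the same operator acting on the coordinates in $J$ only. It
multiplies $\eta^S$ by $a_{|S \cap J|}$. By Fubini's theorem, and since a
function of $|J|$ variables is also a function of $n$ variables,
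\begin{equation} \label{fubini}
\|A^J\|_n \le \|A\|_{|J|} \le \|A\|_n .
\end{equation}

Let $(\lambda_i)$ be finitely many nonnegative numbers with sum $1$. A
{\em random partition with weights} $(\lambda_i)$ is a partition $(J_i)$ of
$\{1, \ldots, n\}$ obtained by placing each coordinate, independently of the
others, in $J_i$ with probability $\lambda_i$. Some blocks may be empty.
Such partitions are a standard device in decoupling.

\begin{lemma} \label{partition}
For a random partition with weights $(\lambda_i)$ and any scalars
$(\rho_i)$,
\begin{equation} \label{additive}
\E \prod_i P_{\rho_i}^{J_i} = P_{\sum_i \lambda_i \rho_i}.
\end{equation}
For a random partition with $d$ equal weights,
\begin{equation} \label{level d}
\E \prod_{i=1}^d R^{J_i} = \frac{d!}{d^d} \, R_d .
\end{equation}
\end{lemma}

\begin{proof}
All these operators are diagonal in the Walsh system. The product in
\eqref{additive} multiplies $\eta^S$ by $\prod_{j \in S} \rho_{i(j)}$, where
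$J_{i(j)}$ is the block containing $j$. The factors are independent and each
has mean $\sum_i \lambda_i \rho_i$. The product in \eqref{level d} keeps
$\eta^S$ if every block contains exactly one element of $S$, and annihilates
it otherwise. This event has probability $d!/d^d$ if $|S| = d$, and is
impossible if $|S| \ne d$.
\end{proof}

By \eqref{fubini} and \eqref{level d},
\begin{equation} \label{Rd}
\|R_d\|_n \le (e K_n)^d \qquad \text{for all } d \ge 0 .
\end{equation}
It is known that $\|R_d\|$ grows at most exponentially in a $K$-convex space
\cite{Pi82}. What matters here is that the base in \eqref{Rd} is a multiple
of $K_n$ itself.

\begin{lemma} \label{taylor}
For all $n \ge 1$ and $-1 \le \rho \le 1$,
$$
\| Q_\rho - \rho R \|_n \le 200 \, (|\rho| K_n)^3 .
$$
\end{lemma}

\begin{proof}
Put $b = |\rho| K_n$. If $b \le 1/(2e)$, then by \eqref{Rd} the norm is at
most $(eb)^3 + (eb)^5 + \cdots \le \frac43 e^3 b^3$. If $b > 1/(2e)$, it is
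at most $1 + b \le \big( (2e)^3 + (2e)^2 \big) b^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noise}]
The upper bound follows from Lemma \ref{taylor} and $w(s) \le 1$. For the
lower bound, Lemma \ref{taylor} shows that
\begin{equation} \label{linear range}
\|Q_\rho\|_n \ge \rho K_n / 2
\qquad \text{whenever } 0 < \rho K_n \le 1/20 .
\end{equation}
If $sK \le 1/20$, apply this with $\rho = s$ and take the supremum over $n$.
Otherwise $s K_n > 1/20$ for some $n$. Since $K_n$ is finite, we can apply
\eqref{linear range} with $\rho = 1/(20 K_n) < s$. This gives
$w(s) \ge w(\rho) \ge 1/40$.
\end{proof}

We now relate $w$ to Rademacher averages. Let $\tau_m = \tau_m(X) \le 1$ be
the least number such that, for all $x_1, \ldots, x_m \in X$,
$$
\E \Big\| \frac1m \sum_{i=1}^m \eta_i x_i \Big\|^2
\le \tau_m^2 \cdot \frac1m \sum_{i=1}^m \|x_i\|^2 .
$$
Thus $\sqrt{m} \, \tau_m$ is the type $2$ constant computed on $m$ vectors.

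\begin{lemma} \label{majority}
For every $m \ge 1$ we have $w \big( 1/\sqrt{3m} \big) \le \tau_m$.
\end{lemma}

\begin{proof}
Let $\eta^0, \eta^1, \ldots, \eta^m$ be independent uniform points of
$\Omega_n$. Define $\zeta \in \Omega_n$ by a majority vote in which $\eta^0$
breaks the ties:
$$
\zeta_j = {\rm sign} \big( \eta^1_j + \cdots + \eta^m_j
          + \tfrac12 \eta^0_j \big).
$$
Then $\zeta$ is uniform. By symmetry, for $1 \le i \le m$ the number
$s = \E \, \eta^i_j \zeta_j$ equals $\E |\Sigma| / m$, where $\Sigma$ is a
sum of $m$ independent signs. As $\E \Sigma^2 = m$ and
$\E \Sigma^4 \le 3m^2$, H\"older's inequality gives $s \ge 1/\sqrt{3m}$.
Different coordinates $j$ are independent, and
$\E [\eta^i_j \mid \zeta_j] = s \zeta_j$. Hence
$\E [ g(\eta^i) \mid \zeta ] = P_s g(\zeta)$ for every function $g$ and
every $1 \le i \le m$.

Given $f$, apply this to $g(\eta) = (f(\eta) - f(-\eta))/2$ and average
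over $i$:
$$
Q_s f (\zeta) = P_s g(\zeta)
= \E \Big[ \frac1m \sum_{i=1}^m g(\eta^i) \, \Big| \, \zeta \Big].
$$
Since $g$ is odd, the vectors $g(\eta^i)$ are independent and symmetric. So
we may multiply them by independent signs without changing their joint law.
By Jensen's inequality and the definition of $\tau_m$,
$$
\|Q_s f\|_{L_2}^2
\le \E \Big\| \frac1m \sum_{i=1}^m g(\eta^i) \Big\|^2
\le \tau_m^2 \|g\|_{L_2}^2 \le \tau_m^2 \|f\|_{L_2}^2 .
$$
Thus $w(s) \le \tau_m$, and the lemma follows because $w$ is nondecreasing.
\end{proof}

Together, Theorem \ref{noise} and Lemma \ref{majority} give the following.

\begin{corollary} \label{pisier}
If $\tau_m(X) < 1/40$ for some $m$, then
$K(X) \le 2 \sqrt{3m} \; \tau_m(X)$.
\end{corollary}

\noindent {\bf Remark.} This already proves Pisier's theorem. Suppose that
$X$ contains no $(1+\e)$-copy of $\ell_1^k$ for some $k$ and $\e$. It is
classical that $\tau_m < 1$ for some $m$ (Lemma \ref{elton} below gives a
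proof), and that $\tau_{ml} \le \tau_m \tau_l$ (see \cite{MS}). So
$\tau_{m^j} < 1/40$ for large $j$, and $K(X)$ is finite.

\section{Almost isometric copies of $\ell_1^k$} \label{s:isometric}

The absence of a $(1+\e)$-copy of $\ell_1^k$ yields only
$\tau_m \le 1 - c\e$ for $m$ of order $k$. Raising $m$ to a large power, as
in the remark above, would destroy the exponent in \eqref{main upper}. The
main result of this section shows that any gap between $w(s)$ and $1$ can be
used directly.

\begin{theorem} \label{gap}
If $w(s) \le 1 - \delta$ for some $0 < s \le 1$ and $0 < \delta \le 1$, then
$$
K(X) \le \frac{C \log(2/\delta)}{\delta s}.
$$
\end{theorem}

The proof uses the symmetric differences
$$
D_h F(t) = \frac{F(t+h) - F(t-h)}{2}.
$$
If $|F| \le 1$, then trivially $|D_h^m F| \le 1$. The idea that an
exponential gain over this bound forces $F$ to be smooth is due to
A.~Beurling \cite{Be}. We need the following quantitative version.

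\begin{lemma} \label{differences}
Let $F : [-1,1] \to [-1,1]$ be a $C^\infty$ function and let
$0 < \delta \le 1$. Assume that
$$
|D_h^m F(t)| \le (1-\delta)^m
\qquad \text{whenever } m \ge 1, \ h > 0 \text{ and } |t| + mh \le 1 .
$$
Then $|F'(0)| \le C \delta^{-1} \log(2/\delta)$.
\end{lemma}

\begin{proof}
Fix, once and for all, a $C^\infty$ function $\chi : \R \to [0,1]$ supported
in $[-1/4, 1/4]$ and equal to $1$ near $0$. Put $G = \chi F$, extended by
zero to $\R$, and $\widehat G(\xi) = \int G(t) e^{-i\xi t} dt$. We claim
that
\begin{equation} \label{decay}
|\widehat G(\xi)| \le 4 e^{-\delta |\xi| / 4\pi} + C |\xi|^{-3}
\qquad \text{for } |\xi| \ge 2\pi .
\end{equation}

As $G$ is real, we may assume $\xi \ge 2\pi$. Set
$$
h = \frac{\pi}{2\xi}, \qquad
m = \Big\lfloor \frac{\xi}{2\pi} \Big\rfloor, \qquad
\text{so that} \quad mh \le \frac14, \quad m \ge \frac{\xi}{4\pi}.
$$
Write $u(t) = e^{-i\xi t}$ and $A\psi(t) = (\psi(t+h) + \psi(t-h))/2$. Since
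$u(t \pm h) = \mp i u(t)$, we have $D_h (\psi u) = -i (A\psi) u$ for every
function $\psi$. If $\psi$ is integrable and supported in $[-3/4, 3/4]$, we
can iterate this identity and move the differences to $F$:
\begin{equation} \label{by parts}
\Big| \int F \, (A^m \psi) \, u \Big|
= \Big| \int F \, D_h^m (\psi u) \Big|
= \Big| \int (D_h^m F) \, \psi u \Big|
\le (1-\delta)^m \|\psi\|_1 .
\end{equation}

We choose $\psi$ so that $A^m \psi$ is close to $\chi$. Let $B = I - A^m$
and $\psi = (I + B + B^2) \chi$. The operator $B$ has norm at most $2$ on
$L_1(\R)$ and enlarges supports by at most $mh \le 1/4$ on each side. So
$\psi$ is supported in $[-3/4, 3/4]$, the function $B^3 \chi$ is supported
in $[-1,1]$, and $\|\psi\|_1 \le 7 \|\chi\|_1 \le 4$. Moreover,
$$
\chi = A^m \psi + B^3 \chi .
$$
Next, $A^m \varphi(t) = \E \varphi(t + h\Sigma)$, where $\Sigma$ is a sum of
$m$ independent signs. Taylor's formula gives
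$\|B\varphi\|_1 \le \frac12 m h^2 \|\varphi''\|_1 \le \frac{h}{8}
\|\varphi''\|_1$ for smooth compactly supported $\varphi$. As $B$ commutes
with differentiation,
$$
\|B^3 \chi\|_1 \le (h/8)^3 \|\chi^{(6)}\|_1 \le C \xi^{-3}.
$$
Together with \eqref{by parts} and $|F| \le 1$, this proves \eqref{decay}.

Now fix a $C^\infty$ function $\phi : \R \to [0,1]$ with compact support
that equals $1$ on $[-1,1]$. Let
$\lambda = 16 \pi \delta^{-1} \log(2/\delta) \ge 2\pi$. By Fourier
inversion,
$$
F'(0) = G'(0)
= \frac{1}{2\pi} \int i\xi \, \phi(\xi/\lambda) \, \widehat G(\xi) \, d\xi
+ \frac{1}{2\pi} \int i\xi \, \big( 1 - \phi(\xi/\lambda) \big)
  \widehat G(\xi) \, d\xi .
$$
The first term equals $\int G(t) \lambda^2 \kappa(\lambda t) \, dt$, where
$\kappa(t) = \frac{1}{2\pi} \int i\xi \phi(\xi) e^{-i\xi t} d\xi$ is a fixed
Schwartz function. Its modulus is therefore at most $\lambda \|\kappa\|_1$.
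By \eqref{decay}, the modulus of the second term is at most
$$
C \int_\lambda^\infty \big( \xi e^{-\delta\xi/4\pi} + \xi^{-2} \big) d\xi
\le C e^{-\delta\lambda/8\pi} \Big( \frac{8\pi}{\delta} \Big)^2 + C \le C .
$$
Hence $|F'(0)| \le C\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Fix $n$ and consider the operator valued polynomial $\Phi(t) = P_{st}$. It
satisfies $\|\Phi(t)\|_n \le 1$ on $[-1,1]$ and $\Phi'(0) = sR$. Let
$|t| + mh \le 1$, and take a random partition $J_0, J_1, \ldots, J_m$ with
weights $1 - mh, h, \ldots, h$. Choose $\rho_0 \in [-1,1]$ such that
$(1 - mh) \rho_0 = st$. By \eqref{additive}, for all signs
$\sigma_1, \ldots, \sigma_m$,
$$
\Phi \big( t + h (\sigma_1 + \cdots + \sigma_m) \big)
= \E \; P_{\rho_0}^{J_0} \prod_{i=1}^m P_{s \sigma_i}^{J_i} .
$$
Multiply both sides by $\sigma_1 \cdots \sigma_m$ and average over the
signs. The result is
$$
D_h^m \Phi(t) = \E \; P_{\rho_0}^{J_0} \prod_{i=1}^m Q_s^{J_i} .
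$$
By \eqref{fubini}, $\|D_h^m \Phi(t)\|_n \le w(s)^m \le (1-\delta)^m$. Apply
Lemma \ref{differences} to the composition of $\Phi$ with a norm one
functional that norms $\Phi'(0)$. We obtain
$s K_n \le C \delta^{-1} \log(2/\delta)$, and $n$ was arbitrary.
\end{proof}

It remains to pass from $\tau_m$ to copies of $\ell_1^k$. The next lemma is
a form of the almost isometric case of Elton's Theorem \cite{E}, and the
counting argument is essentially his. We include the proof because we need
the linear dependence on $\e$ and vectors of unequal norms.

\begin{lemma} \label{elton}
Let $k \ge 2$ and $0 < \e \le 1$. If $X$ contains no $(1+\e)$-copy of
$\ell_1^k$, then $\tau_{20k}(X) \le 1 - \e/480$.
\end{lemma}

\begin{proof}
Put $m = 20k$ and $\delta = \e/480$, and assume that $\tau_m > 1 - \delta$.
Then there are unit vectors $u_i$ and numbers $a_i \ge 0$ with
$\frac1m \sum a_i^2 = 1$, such that
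$Z(\eta) = \| \frac1m \sum \eta_i a_i u_i \|$ satisfies
$\E Z^2 \ge 1 - 2\delta$. Let $\bar a = \frac1m \sum a_i$. Since
$Z \le \bar a \le 1$,
$$
1 - 2\delta \le \E Z \le \bar a \le 1 .
$$
In particular $\frac1m \sum (a_i - 1)^2 = 2 - 2\bar a \le 4\delta$. So at
most $16 \delta m$ of the numbers $a_i$ are smaller than $1/2$.

For each $\eta \in \Omega_m$ choose $x_\eta^* \in B_{X^*}$ that norms
$\sum \eta_i a_i u_i$. Then
$$
\E \sum_{i=1}^m a_i \big( 1 - \eta_i x_\eta^*(u_i) \big)
= m (\bar a - \E Z) \le 2\delta m ,
$$
and all the summands are nonnegative. Let
$$
B(\eta) = \{ i : \ \eta_i x_\eta^*(u_i) < 1 - \e/2 \}.
$$
An index $i \in B(\eta)$ with $a_i \ge 1/2$ contributes at least $\e/4$ to
the sum above. Hence
$\E |B(\eta)| \le 16 \delta m + 8 \delta m / \e \le m/20$. It follows that
$|B(\eta)| \le m/10$ for at least $2^{m-1}$ points $\eta$.

Fix a set $B$ with $|B| \le m/10$, and let
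$\mathcal{A}_B = \{ \eta : B(\eta) = B \}$. Suppose that $\mathcal{A}_B$
realizes all sign patterns on some set $I$ of $k$ coordinates outside $B$.
Given real numbers $(b_i)_{i \in I}$, we could then pick
$\eta \in \mathcal{A}_B$ that matches their signs. Applying $x_\eta^*$ would
give
$$
\Big\| \sum_{i \in I} b_i u_i \Big\| \ge (1 - \e/2) \sum_{i \in I} |b_i|
\ge \frac{1}{1+\e} \sum_{i \in I} |b_i| ,
$$
contrary to the hypothesis. So there is no such $I$. By the Sauer-Shelah
Lemma (see \cite{LT}, \S 14.3), applied on the complement of $B$,
$$
|\mathcal{A}_B| \le 2^{m/10} \sum_{j < k} \binom{m}{j}.
$$
Now sum over $B$ and use $\sum_{j \le \alpha m} \binom{m}{j} \le
2^{H(\alpha) m}$ for $\alpha \le 1/2$, where $H$ is the binary entropy.
Since $H(1/10) < 0.47$ and $H(1/20) < 0.29$, we get
$$
2^{m-1} \le 2^{0.47 m} \cdot 2^{0.1 m} \cdot 2^{0.29 m} = 2^{0.86 m}.
$$
This is false for $m \ge 40$.
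\end{proof}

\begin{proof}[Proof of \eqref{main upper}]
By Lemmas \ref{majority} and \ref{elton},
$w(1/\sqrt{60k}) \le 1 - \e/480$. Apply Theorem \ref{gap}.
\end{proof}

\section{Optimality} \label{s:optimal}

One family of spaces shows that both Theorem \ref{main} and \eqref{new} are
sharp up to the logarithmic factor. The use of complex Riesz products goes
back to Bourgain's example \cite{Bo}, to which the case $r = 2$ below
corresponds.

\begin{theorem} \label{example}
Let $r \ge 2$ and $0 < \theta \le 1$, and define $p$ by
$1/p = 1 - \theta/2$. There is a finite dimensional normed space $X$ such
that
$$
T_p(X) \le (r-1)^{\theta/2}
\qquad \text{and} \qquad
K(X) \ge \frac{\sqrt{r-1}}{e^2 \, \theta}.
$$
\end{theorem}

\begin{proof}
Put $\lambda = \sqrt{r-1}/\theta$, fix an integer $n \ge \lambda^2$, and let
$$
a = \sqrt{\frac{1}{n\theta}}, \qquad b = \sqrt{\frac{r-1}{n\theta}} .
$$
Then $ab = \lambda/n$ and $b^2 \le \theta \le 1$. Let $Y_1$ be the complex
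space $L_r(\Omega_n)$, in duality with $L_q(\Omega_n)$, $q = r/(r-1)$,
through $\langle u, v \rangle = \E_\omega u(\omega) v(\omega)$. For
$\eta, \zeta \in \Omega_n$ define the functions
$$
f_\eta(\omega) = \prod_{j=1}^n (1 + i a \eta_j \omega_j), \qquad
g_\zeta(\omega) = \prod_{j=1}^n (1 + b \zeta_j \omega_j).
$$
We need three estimates. First,
$$
|\langle f_\eta, g_\zeta \rangle|
= \prod_{j=1}^n |1 + i ab \, \eta_j \zeta_j|
= (1 + \lambda^2/n^2)^{n/2} \le e^{1/2}.
$$
Second, $\|f_\eta\|_r = (1 + a^2)^{n/2} \le e^{1/(2\theta)}$. Third, since
$1 < q \le 2$, the even binomial coefficients $\binom{q}{2l}$ are
nonnegative, and therefore
$$
\frac{(1+b)^q + (1-b)^q}{2} = \sum_{l \ge 0} \binom{q}{2l} b^{2l}
\le 1 + (2^{q-1} - 1) b^2 \le 1 + \frac{b^2}{r-1}.
$$
This gives $\|g_\zeta\|_q \le e^{1/\theta}$.

Let $Y_0$ be the same vector space as $Y_1$, with the norm
$$
\|u\|_{Y_0} = \max \Big\{ \max_\zeta |\langle u, g_\zeta \rangle|, \
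              e^{-1/(2\theta)} \|u\|_r \Big\}.
$$
Then $\|f_\eta\|_{Y_0} \le e^{1/2}$ and $\|g_\zeta\|_{Y_0^*} \le 1$. We take
for $X$ the complex interpolation space $[Y_0, Y_1]_\theta$, or $Y_1$ itself
if $\theta = 1$. By the interpolation inequalities for vectors and for
functionals,
$$
\|f_\eta\|_X \le e^{(1-\theta)/2} \, e^{1/2} \le e, \qquad
\|g_\zeta\|_{X^*} \le e .
$$

Consider the $X$-valued function $\eta \mapsto f_\eta$. The value of its
Rademacher projection at $\eta$ is the vector
$v_\eta(\omega) = ia \sum_j \eta_j \omega_j$. Since
$\langle v_\eta, g_\eta \rangle = i abn = i\lambda$, we have
$\|v_\eta\|_X \ge \lambda/e$ for every $\eta$. Thus $K(X) \ge \lambda/e^2$.

To estimate the type, consider the map
$(x_l)_{l \le m} \mapsto \sum_l \eta_l x_l$. It has norm at most $1$ from
$\ell_1^m(Y_0)$ to $L_2(\Omega_m; Y_0)$. By Khinchine's inequality with
constant $\sqrt{r-1}$, it has norm at most $\sqrt{r-1}$ from $\ell_2^m(Y_1)$
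to $L_2(\Omega_m; Y_1)$. Complex interpolation commutes isometrically with
forming vector valued Lebesgue spaces (\cite{BL}, Theorem 5.1.2). So the map
has norm at most $(r-1)^{\theta/2}$ from $\ell_p^m(X)$ to
$L_2(\Omega_m; X)$.
\end{proof}

\begin{proof}[Proof of \eqref{main lower}]
Apply Theorem \ref{example} with $r = 1 + k/2$ and $\theta = 3\e$. Then
$K(X) \ge c \sqrt{k}/\e$. If $X$ contained a $(1+\e)$-copy of $\ell_1^k$, we
would have
$$
\frac{k}{1+\e} \le T_p(X) \, k^{1/p}
\le (k/2)^{\theta/2} \, k^{1 - \theta/2} = 2^{-3\e/2} \, k .
$$
This is impossible, since $2^{3\e/2} > e^{\e} > 1 + \e$. The proof of
Theorem \ref{main} is complete.
\end{proof}

\section{Applications} \label{s:applications}

We begin with the estimate \eqref{new}.

\begin{corollary} \label{infratype}
For every Banach space $X$ and every $1 < p \le 2$,
$$
K(X) \le C p' \log(p') \cdot I_p(X)^{p'/2}.
$$
Conversely, for every $T \ge 1$ there is a space $X$ with $T_p(X) \le T$ and
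$K(X) \ge c p' \, T^{p'/2}$.
\end{corollary}

\begin{proof}
Assume that $I = I_p(X)$ is finite, and put $\e = 1/(2p')$. If $X$ contains
a $(1+\e)$-copy of $\ell_1^k$, then $k/(1+\e) \le I k^{1/p}$, so
$k \le (1+\e)^{p'} I^{p'} \le 2 I^{p'}$. Hence \eqref{main upper} applies
with $k = \lfloor 2 I^{p'} \rfloor + 1 \le 3 I^{p'}$. For the converse, use
Theorem \ref{example} with $\theta = 2/p'$ and $r = 1 + T^{p'}$.
\end{proof}

Next we prove \eqref{growth}. It says that the norms $K_n(X)$ grow at the
maximal possible rate until they reach the order of their limit.

\begin{theorem} \label{few}
For every Banach space $X$ and every $m \ge 1$,
$$
c \min \{ \sqrt{m}, K(X) \} \le K_m(X) \le \min \{ \sqrt{m}, K(X) \}.
$$
\end{theorem}

\begin{proof}
On $\Omega_m$, the operator $R$ is the convolution with the function
$\Sigma(\sigma) = \sigma_1 + \cdots + \sigma_m$, whose $L_1$-norm is at most
$\sqrt m$. This gives the upper bound.

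For the lower bound, fix $n$ and a partition $J_1, \ldots, J_m$ of
$\{1, \ldots, n\}$. For $\sigma \in \Omega_m$ let
$U_\sigma = \prod_i P_{\sigma_i}^{J_i}$. This is the isometry of
$L_2(\Omega_n; X)$ that multiplies the variables in $J_i$ by $\sigma_i$. Put
$V = \E_\sigma \Sigma(\sigma) U_\sigma$. For fixed $f$ and $\eta$, the
Rademacher projection of the function $\sigma \mapsto U_\sigma f(\eta)$ is
$\sigma \mapsto U_\sigma V f(\eta)$. Hence
$$
\E_\sigma \| U_\sigma V f(\eta) \|^2
\le K_m^2 \, \E_\sigma \| U_\sigma f(\eta) \|^2 ,
$$
and averaging over $\eta$ gives $\|V\|_n \le K_m$. Now let the partition be
random, with equal weights. By \eqref{additive} and the symmetry of
$\Sigma$, the mean of $V$ is
$\E \, \Sigma P_{\Sigma/m} = \E \, \Sigma Q_{\Sigma/m}$. Using Lemma
\ref{taylor} together with $\E \Sigma^2 = m$ and $\E \Sigma^4 \le 3m^2$, we
obtain
$$
K_m \ge K_n - 600 K_n^3 / m .
$$
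In particular, $K_m \ge K_n/2$ whenever $K_n \le b$, where
$b = \sqrt{m/1200}$.

If $K \le b$, this gives $K_m \ge K/2$. If $b \le 2$, then
$K_m \ge 1 \ge b/2$. In the remaining case $2 < b < K$, let $n$ be the
largest integer with $K_n \le b$; it exists because $K_1 = 1$ and $K_n$
increases to $K$. Separating the last variable shows that
$K_{n+1} \le K_n + 1$. So $K_n \ge b - 1 \ge b/2$, and $K_m \ge b/4$.
\end{proof}

For example, an $N$-dimensional space satisfies $K(X) \le C \log(2N)$. So
its $K$-convexity constant can be computed, up to an absolute factor, on
functions of $\lceil \log^2 (2N) \rceil$ variables.

We turn to the heat semigroup $P_{e^{-z}}$. For a complex Banach space $X$,
let $\alpha(X)$ be the supremum of the angles $0 \le \alpha \le \pi/4$ such
that $\|P_{e^{-z}}\|_n \le 2$ for all $n$ and all $z \ne 0$ with
$|\arg z| \le \alpha$.

\begin{theorem} \label{angle}
For every complex Banach space, $c/K(X) \le \alpha(X) \le C/K(X)$.
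\end{theorem}

\begin{proof}
By \eqref{fubini} and \eqref{additive}, for every complex $\rho$,
\begin{equation} \label{convex}
\| P_{\lambda \rho + (1-\lambda) t} \|_n \le \|P_\rho\|_n
\qquad \text{if } 0 \le \lambda \le 1 \text{ and } -1 \le t \le 1 .
\end{equation}
Suppose that $K < \infty$. By \eqref{Rd}, $\|P_\rho\|_n \le 2$ for
$|\rho| \le 1/(2eK)$. Let $z = x + iy$ with $x > 0$ and $|y| \le x/(2eK)$.
Write $e^{-z} = \lambda \rho + (1-\lambda)$ with $\lambda = 1 - e^{-x}$.
Then
$$
|\rho| = \frac{|e^{-iy} - 1|}{e^x - 1} \le \frac{|y|}{x} \le \frac{1}{2eK}.
$$
So \eqref{convex} gives $\|P_{e^{-z}}\|_n \le 2$, and $\alpha(X) \ge c/K$.

Conversely, let the bound hold in a sector of angle $\alpha > 0$. The image
of this sector under $e^{-z}$ contains a disc with center $1/e$ and radius
$c\alpha$. By \eqref{convex} with $\lambda = 1/2$ and $t = -1/e$, we have
$\|P_\rho\|_n \le 2$ for $|\rho| \le c\alpha/2$. Cauchy's formula now gives
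$K_n \le C/\alpha$.
\end{proof}

Finally, Theorem \ref{main} can be inserted in any estimate that involves
$K(X)$. We record two classical ones. Let $C_q$ denote the cotype $q$
constant, defined with second moments. Then
$T_p(X) \le K(X) \, C_{p'}(X^*)$ \cite{MP}. Also, by the theorem of
T.~Figiel and N.~Tomczak-Jaegermann (\cite{FT}, see \cite{Pi89}), the unit
ball of an $N$-dimensional space $X$ has a linear image $D \subset \R^N$
with $M_D M^*_D \le C K(X)$. Here $M_D$ and $M^*_D$ are the averages over
the unit sphere of the norm of $D$ and of the dual norm.

\begin{corollary} \label{bodies}
Assume that $X$ contains no $\frac43$-copy of $\ell_1^k$. Then
$$
T_p(X) \le C \sqrt{k} \; C_{p'}(X^*) \qquad \text{for all } 1 < p \le 2 .
$$
If $X$ is finite dimensional, then its unit ball has a linear image $D$ such
that
$$
M_D M^*_D \le C \sqrt{k}.
$$
\end{corollary}

Both bounds are attained by $X = \ell_\infty^N$, where $k$ is of order
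$\log N$ and we take $p = 2$. The estimate $M_D M^*_D \le C \sqrt{\log N}$
has been conjectured for all symmetric convex bodies in a suitable position
(see \cite{PP}). Since $K(X) = K(X^*)$, it holds whenever one of the spaces
$X$, $X^*$ has no $\frac43$-copy of $\ell_1^k$ with $k$ of order $\log N$.

\end{document}
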